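\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
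\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

\title[The $p$-adic group ring of a finite reductive group]{Frobenius bimodules and the $p$-adic group ring of a finite reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the group ring of a finite group of Lie type over the Witt vectors of its defining characteristic, up to Morita equivalence, in terms of the enveloping algebra. The characteristic is assumed to be odd and very good.

The description rests on a class of $p$-adic bimodules which lift the Frobenius twist. Each of them yields both a characteristic zero representation of the finite group and modules over the algebraic group. The centre of the enveloping algebra acts on the resulting projective modules of the finite group, and for large $q$ its generalized eigenspaces are given by Deligne--Lusztig characters.

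As applications, we show that the endomorphism rings of generic projective modules are flat deformations of endomorphism rings of tilting modules, and we prove an analogue of Soergel's Endomorphismensatz for finite reductive groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma=G(\mathbb{F}_q)$ be a finite reductive group in characteristic $p$, and let $\O$ be the ring of Witt vectors of $\kk=\overline{\mathbb{F}}_p$. The ordinary representations of $\Gamma$, its modular representations and the reduction map between them are all encoded in the ring $\O\Gamma$. At the level of characters, reduction is governed by the algebraic group $G$. Jantzen \cite{J81} proved this for Deligne--Lusztig characters. Lusztig \cite{L21} conjectured a formula for unipotent characters in terms of cells, and Bezrukavnikov, Finkelberg, Kazhdan and Morton-Ferguson \cite{BFKM} established such a formula, whose terms are explicit virtual $G$-modules $M_w$. They ask whether something lies behind these identities: a single object, possibly motivic, from which one can extract a characteristic zero representation of $\Gamma$ as well as a $G$-module.

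The difficulty is that the Frobenius endomorphism $F$ of $G_\kk$ does not lift to $\O$. With coefficients in $\kk$, the representations of $\Gamma$ form the categorical trace of $F$ on the representations of $G$; see Achar--Dhillon--Riche \cite{ADR}. With $\ell$-adic coefficients, $\ell\neq p$, they are described by traces of Hecke categories \cite{L15,Et24,Zhu,Et26}. Neither theory sees $\O\Gamma$. This ring has been determined for $SL_2(q)$ by Nebe and Eisele \cite{Ne,Ei}, and lattices in generic Deligne--Lusztig representations of $GL_3(q)$ are described in \cite{LLHLM}. We know of no description of it for general $G$.

Our starting point is that $F$ does lift as a \emph{bimodule}. We assume that $G$ is almost simple and simply connected, and that $p$ is odd and very good. Let $U$ be the $p$-adically completed enveloping algebra of $G$ over $\O$. In Section \ref{sec:bimod} we define \emph{Frobenius bimodules}. These are $U$-bimodules equivariant for the group of pairs $(g,h)\in G\times G$ with $h\equiv F(g)\bmod p$. Let $\St$ be the Steinberg module, and let $\CT$ be the class of direct summands of the $G_\kk$-modules $V\otimes\St$ with $V$ tilting. Let $\CH$ be the monoidal category of Harish-Chandra bimodules $V\otimes U$ with $V$ a tilting lattice.

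\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $Q\in\CT$ there is a Frobenius bimodule $\tilde Q$ with reduction $Q\otimes F^*U_\kk$, unique up to isomorphism. These bimodules form an $\CH$-bimodule category $\CC$.
\item For every $G$-lattice $Y$, the module $\tilde Q\otimes_UY$ is a $G$-lattice with reduction $Q\otimes F^*Y_\kk$. The module $\tr(\tilde Q)=\tilde Q/[U,\tilde Q]$ is a projective $\O\Gamma$-module with reduction $Q|_\Gamma$.
\item The functor $\tr$ induces an equivalence from the idempotent completion of the trace category $\Tr(\CH,\CC)$ to the category of finitely generated projective $\O\Gamma$-modules.
\end{enumerate}
\end{theorem}

The trace category is given by generators and relations in Definition \ref{def:trace}. There is no genericity assumption, so the theorem describes all of $\O\Gamma$, including the part which involves unipotent representations.

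The mechanism is already visible for $\mathbb{G}_m$. There $U=\O\langle s\rangle$, and the lift of a character $\mu\in\BZ$ is $U$ with $s$ acting on the left as $qs+\mu$. Tensoring with the character $n$ gives the character $qn+\mu$. The trace is a line on which $\mathbb{F}_q^\times$ acts by the Teichm\"uller lift of $\mu$, and on which $s$ acts by the rational number $\mu/(1-q)$.

In general the Harish-Chandra centre $Z=\O[\ft^*]^W$ acts on $\tr(\tilde Q)$. Write $\tr(\tilde Q)_\lambda$ for its generalized eigenspaces in characteristic zero. Let $X$ be the weight lattice and $N$ the number of positive roots. For $w\in W$ and $\mu\in X$, let $R_w(\mu)$ be the corresponding Deligne--Lusztig character, with the sign which makes its degree positive, and put
\[
\lambda_{w,\mu}=(w-F)^{-1}\mu\in X\otimes\BZ_{(p)}.
\]

\begin{theorem}\label{thm:DL}
The eigenvalues of $Z$ on the modules $\tr(\tilde Q)$ are rational weights. Those on whose generalized eigenspaces a given irreducible representation of $\Gamma$ occurs lie in a single orbit of $W\ltimes X$. If $q>4N|W|+1$ and $\ch Q=\ch\St\cdot\sum_\mu m_\mu e^\mu$, then the character of $\tr(\tilde Q)_\lambda$ is
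\begin{equation}\label{eq:DL}
\frac1{|W|}\sum_{(w,\mu)\,:\,\lambda_{w,\mu}\in W\lambda}m_\mu\,R_w(\mu).
\end{equation}
\end{theorem}

Thus the semisimple parameter of a representation of $\Gamma$ is an infinitesimal character, and the unipotent representations are those for which it is integral. The proof also constructs each individual $R_w(\mu)$ from projective functors on category $\O$.

The two functors in Theorem \ref{thm:main}(ii) allow one to compare $\Gamma$ with $G$ integrally. Fix a $W$-invariant Euclidean norm on $X$. We call $\lambda\in X$ \emph{$c$-generic} if $w\lambda-\lambda$ has distance greater than $c$ from $pX$ for all $w\neq1$. The \emph{lowest alcove} is given by $0<\langle\lambda,\alpha^\vee\rangle<p$ for all positive roots $\alpha$. We write $z_l$ and $z_r$ for the left and right actions of $z\in Z$ on a bimodule.

\begin{theorem}\label{thm:generic}
For every $b>0$ there is a constant $c$, depending only on $b$ and the root system, with the following property. Let $\lambda$ be a $c$-generic weight in the lowest alcove, and let $Y$ be the Weyl lattice of highest weight $\lambda-\rho$. Let $Q\in\CT$ have generalized infinitesimal character $\lambda\bmod p$ and weights of norm at most $bq$. Put $\sE=\End(\tilde Q)$. Then
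\begin{align*}
\sE/(z_r-z(\lambda):z\in Z)&\cong\End_G(\tilde Q\otimes_UY),\\
\sE/(z_r-z_l:z\in Z)&\cong\End_{\O\Gamma}(\tr\tilde Q).
\end{align*}
These two rings are the fibres at $t=0$ and $t=1$ of an algebra which is free of finite rank over $\O\langle t\rangle$.
\end{theorem}

Here $\tilde Q\otimes_UY$ is a tilting lattice. So the theorem is a version for orders of the classical coincidence between the generic decomposition patterns of Weyl modules and of Deligne--Lusztig characters \cite{J81}. Finally, we compute a family of endomorphism rings explicitly, in analogy with Soergel's Endomorphismensatz \cite{So}.

\begin{theorem}\label{thm:endo}
Assume $q>4N|W|+1$. Let $\mu\in X$ lie in the lowest alcove, and suppose that the characters $R_w(\mu)$, $w\in W$, are irreducible and pairwise distinct. Then their sum is the character of an indecomposable projective $\O\Gamma$-module $P$, and
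\[
\End_{\O\Gamma}(P)\cong\O[[x]]\big/\big(f(x)-f(F(x+\mu)):f\in\O[\ft^*]^W\big),
\]
where $x$ is a system of linear coordinates on $\ft^*$.
\end{theorem}

Frobenius bimodules have both of the realizations asked for in \cite{BFKM}. We do not construct a motive, however, and we do not lift the individual $M_w$. Our bimodules lift projective modules, and other representations are reached through Theorem \ref{thm:main}(iii).

Several ideas come from elsewhere. The definition of a Frobenius bimodule is modelled on the bimodule $F^*\widehat{\mathcal D}$ of Berthelot's Frobenius descent \cite{Be}; see also \cite{Gr} for $SL_2$. For split $G$ and $q=p$, the group which acts is essentially Buium's first arithmetic jet group \cite{Bu}. Deforming projective modules of Frobenius kernels over a space of weights goes back to \cite{AJS}. The trace category is a variant of the twisted horizontal trace of \cite{BPW}.

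\section{Setup}

\subsection{Preliminaries}
Let $p$ be an odd prime, and let $K$ be the fraction field of $\O$. Let $G$ be a split almost simple simply connected group scheme over $\O$ for which $p$ is very good. Let $F$ be the Frobenius endomorphism of $G_\kk$ for an $\mathbb{F}_q$-structure, not necessarily split. Put $\Gamma=G(\kk)^F$ and $G_r=\ker F$. Choose a split maximal torus $T$ such that $T_\kk$ is $F$-stable and lies in an $F$-stable Borel subgroup. Then $F$ acts on $X=X^*(T)$, and hence on $\ft^*=X\otimes\O$, as $q$ times an isometry which normalizes $W$ and permutes the positive roots. Let $\rho$ be half the sum of the positive roots. We write $\chi(\lambda)$ for the Weyl character of highest weight $\lambda-\rho$, extended to a $W$-alternating function of $\lambda\in X$.

Let $\g=\Lie G$, and let $U$ be the $p$-adic completion of $U(\g)$. We identify $Z=U(\g)^G$ with $\O[\ft^*]^W$ so that $z$ acts by $z(\lambda)$ on modules of highest weight $\lambda-\rho$. This is a polynomial ring, and $Z_\kk=Z/p$ equals $U_\kk^G=\kk[\ft^*_\kk]^W$; see \cite{De} and \cite[\S9]{J98}. Its $p$-adic completion is $\hat Z$.

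A \emph{$G$-lattice} is a rational $G$-module which is free of finite rank over $\O$. For a $G_\kk$-module $Y$, we write $F^*Y$ for the same vector space with $g$ acting through $F(g)$.

\subsection{Tilting modules}
Let $\Delta(\kappa)$ and $\nabla(\kappa)$ be the Weyl and induced modules of $G_\kk$, and let $\St=\nabla((q-1)\rho)$. We use the following facts from \cite[II.3, II.4, II.10, II.11, II.E]{RAG}.
\begin{itemize}
\item Modules with a good filtration have no higher cohomology. They are closed under tensor products and direct summands. A finite-dimensional one is the quotient of a tilting module by a submodule with a good filtration.
\item Tilting modules are determined by their characters, which span $\BZ[X]^W$. They lift to $G$-lattices, which we call tilting lattices.
\item The module $\St$ is self-dual and tilting. It is simple and projective over $G_r$ and over $\Gamma$, and $\St\otimes F^*\nabla(\kappa)\cong\nabla((q-1)\rho+F\kappa)$.
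\item Since $p$ is very good, the symmetric powers of $\g_\kk$ have good filtrations. Hence so do the terms $U_{\kk,\le n}$ of the PBW filtration.
\end{itemize}

\begin{lemma}\label{lem:T}
Let $Q\in\CT$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $V$ tilting, the modules $Q^*$, $V\otimes Q$ and $Q\otimes F^*V$ lie in $\CT$.
\item If $Y$ has a good filtration, then so has $Q\otimes F^*Y$. In particular $H^i(G_\kk,Q\otimes F^*U_\kk)=0$ for $i>0$.
\item The module $Q$ is projective over $G_r$ and over $\Gamma$. We have $\ch Q=\ch\St\cdot\sum m_\mu e^\mu$, with $W$-invariant integers $m_\mu\ge0$.
\item Every indecomposable projective $\kk\Gamma$-module is a direct summand of the restriction of a module in $\CT$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) follows from the formula for $\St\otimes F^*\nabla(\kappa)$. By duality, $\St\otimes F^*V$ is tilting. It lies in $\CT$ because $\St$ is a summand of $\St\otimes\St^*\otimes\St$, and (a) follows. The character formula in (c) holds because projective $G_rT$-modules are filtered by baby Verma modules.

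For (d), a simple $\kk\Gamma$-module $L$ extends to $G_\kk$ and is a quotient of $\St\otimes\St^*\otimes L$. Over $\Gamma$, the module $\St\otimes Y$ is the direct sum of the modules $\St\otimes L'$, where $L'$ runs over the composition factors of the $G_\kk$-module $Y$. Every $L'$ is a composition factor of some tilting module, and (d) follows.
\end{proof}

\subsection{$p$-adic representations}
A \emph{test algebra} is a commutative $\O$-algebra which is $p$-adically complete and $p$-torsion-free. Let $M$ be a complete torsion-free $\O$-module, and write $M_R$ for its completed tensor product with a test algebra $R$. A \emph{representation} on $M$ of a smooth affine group scheme $H$ is a natural family of $R$-linear actions of $H(R)$ on $M_R$. Taking for $R$ the completions of $\O[H]$ and $\O[H\times H]$, we see that this is the same as a compatible family of rational $H$-module structures on the $M/p^n$. In particular $\Lie H$ acts on $M$.

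As $p$ is odd, $p^n/n!$ tends to $0$ and is divisible by $p$ for $n\geq1$. So for $\xi\in(\Lie H)_R$ the series of distributions $\exp(p\xi)=\sum p^n\xi^n/n!$ converges to a point of $H(R)$. This point acts on every representation by the same series. Put
\[
G^1(R)=\ker\big(G(R)\to G(R/p)\big).
\]
By successive approximation, $\exp\colon p\g_R\to G^1(R)$ is a bijection. The Campbell--Hausdorff series converges on $p\g_R$ \cite[II.8]{Bo}, so
\[
\epsilon\colon G^1(R)\to 1+pU_R,\qquad\epsilon(\exp px)=\sum p^nx^n/n!,
\]
is a group homomorphism. It is $G(R)$-equivariant, and conjugation by $\epsilon(g)$ on $U_R$ is $\Ad_g$.

\subsection{Deligne--Lusztig characters}
For $w\in W$, let $T_w\subset T(\kk)$ be the common kernel of the characters in $(w-F)X$. It is the group of rational points of a maximal torus of type $w$. Using Teichm\"uller lifts, we identify its character group with $X/(w-F)X$. We put $R_w(\mu)=(-1)^{\ell(w)}R_{T_w}(\mu)$, with values in $K$. Its degree is $|\Gamma|/(q^N|T_w|)$, which is prime to $p$.

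By \cite[7.14]{DL}, the Steinberg character is the average of the $R_w(0)$. Together with the character formula \cite[4.2]{DL}, this shows that the projective $\O\Gamma$-module lifting $V\otimes\St$ has character
\begin{equation}\label{eq:proj}
\frac1{|W|}\sum_{w\in W}\sum_{\mu\in X}\dim V_\mu\cdot R_w(\mu).
\end{equation}

\section{Frobenius bimodules}\label{sec:bimod}

\subsection{Definition}
Let $J$ be the dilatation of $G\times G$ along the graph of $F$ in the special fibre \cite[\S3.2]{BLR}. It is a smooth affine group scheme, and for flat $R$ we have
\[
J(R)=\{(g,h)\in G(R)^2\mid h\equiv F(g)\bmod p\}.
\]
Since $dF=0$, we have $\Lie J=\g\oplus p\g$. By smoothness, $F$ lifts to a natural family of maps of sets $\phi\colon G(R)\to G(R)$ on test algebras. Thus the first projection $J(R)\to G(R)$ is surjective, with kernel $1\times G^1(R)$.

\begin{defn}\label{def:frob}
A \emph{Frobenius bimodule} is a $U$-bimodule $M$ over $\O$, free of finite rank as a right module, with a representation of $J$ such that for every test algebra $R$:
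\begin{enumerate}[label=(\alph*)]
\item $(g,h)(umu')=\Ad_g(u)\cdot(g,h)m\cdot\Ad_h(u')$ for $(g,h)\in J(R)$ and $u,u'\in U_R$;
\item $(g,h)m=\epsilon(g)\,m\,\epsilon(h)^{-1}$ for $g,h\in G^1(R)$.
\end{enumerate}
Morphisms are $J$-equivariant bimodule maps.
\end{defn}

By (b), the left action of $\g$ is the action of $\g\oplus0\subset\Lie J$. So a $J$-equivariant map of right modules is automatically a morphism. Again by (b), the action of $(g,h)$ modulo $p$ does not depend on $h$. Hence $M/p$ is a $G_\kk$-equivariant right module over $F^*U_\kk$, which we call the \emph{reduction} of $M$. If it is $Q\otimes F^*U_\kk$, then $\g$ acts on the left through $Q$ alone.

\subsection{Existence and uniqueness}
Let $\CC$ be the category of Frobenius bimodules whose reduction is $Q\otimes F^*U_\kk$ for some $Q\in\CT$.

\begin{prop}\label{prop:hom}
Let $M,M'\in\CC$ have reductions $Q\otimes F^*U_\kk$ and $Q'\otimes F^*U_\kk$. Then $\Hom(M,M')$ is complete and torsion-free, and
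\[
\Hom(M,M')/p=\Hom_{G_\kk}(Q,Q'\otimes F^*U_\kk).
\]
In particular, $M\cong M'$ if $Q\cong Q'$.
\end{prop}
\begin{proof}
Let $E$ be the module of right $U$-linear maps $M\to M'$. The group $J$ acts on it by conjugation. By (b), the subgroup $1\times G^1(R)$ acts trivially. So $E$ is a representation of $G$, and $\Hom(M,M')=E^G=\varprojlim(E/p^n)^G$. We have $E/p=Q^*\otimes Q'\otimes F^*U_\kk$, so $H^1(G_\kk,E/p)=0$ by Lemma \ref{lem:T}. Therefore the transition maps are surjective, and the formula follows. A morphism which is invertible modulo $p$ is invertible.
\end{proof}

\begin{prop}\label{prop:exist}
For every $Q\in\CT$ there is a Frobenius bimodule $\tilde Q$ with reduction $Q\otimes F^*U_\kk$.
\end{prop}
\begin{proof}
Let $M$ be a free right $U$-module with $M/p=Q\otimes U_\kk$. For $h\in G(R)$, call an automorphism $a$ of $M_R$ \emph{$h$-semilinear} if $a(mu)=a(m)\Ad_h(u)$. For $\kappa\in G^1(R)$ put $r(\kappa)m=m\,\epsilon(\kappa)^{-1}$. Then $r$ is an action, $r(\kappa)$ is $\kappa$-semilinear, and
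\begin{equation}\label{eq:semi}
a\,r(\kappa)=r(h\kappa h^{-1})\,a\qquad\text{for every $h$-semilinear $a$.}
\end{equation}

By lifting the matrix coefficients of $Q$, we get a natural family of $\phi(g)$-semilinear automorphisms $a(g)$ which lifts the action of $G_\kk$ on $Q\otimes F^*U_\kk$. For $j=(g,h)$ and $j'=(g',h')$ in $J(R)$, put
\[
\tilde a(j)=r\big(h\phi(g)^{-1}\big)\,a(g),\qquad\delta(j,j')=\tilde a(j)\,\tilde a(j')\,\tilde a(jj')^{-1}.
\]
The map $\tilde a(j)$ is $h$-semilinear, so $\delta(j,j')$ is $U_R$-linear. By \eqref{eq:semi}, changing $h$ or $h'$ conjugates $\delta(j,j')$ by some $r(\kappa)$, which has no effect on a linear map. So $\delta$ depends only on $(g,g')$. By associativity,
\[
\delta(j,j')\,\delta(jj',j'')=\tilde a(j)\,\delta(j',j'')\,\tilde a(j)^{-1}\,\delta(j,j'j'').
\]

Suppose that $\delta\equiv1\bmod p^n$, as is the case for $n=1$. Then the reduction of $(\delta-1)/p^n$ is a Hochschild $2$-cocycle of $G_\kk$ with values in $Q^*\otimes Q\otimes F^*U_\kk$. By Lemma \ref{lem:T} it is the coboundary of a $1$-cochain. Lift this cochain to a natural family $\beta(g)$ of $U_R$-linear maps, and replace $a(g)$ by $(1-p^n\beta(g))a(g)$. Then $\delta\equiv1\bmod p^{n+1}$. In the limit $\tilde a$ is a representation of $J$, with $\tilde a(1,\kappa)=r(\kappa)$.

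Let $\g$ act on the left through $\g\oplus0\subset\Lie J$. This action commutes with the right action, since the second projection kills $\g\oplus0$. It extends to $U$ by completeness. Condition (a) holds because $\Ad_{(g,h)}(x,0)=(\Ad_gx,0)$. Condition (b) holds because $(\exp px,1)=\exp p(x,0)$ in $J(R)$.
\end{proof}

For a tilting lattice $V$, let $B_V=V\otimes U$. Here $U$ acts on the right by multiplication, $x\in\g$ acts on the left by $x\otimes1+1\otimes x$, and $G$ acts diagonally. A basis of $V$ is a basis of $B_V$ on either side, and $g\in G^1(R)$ acts by conjugation with $\epsilon(g)$. Let $\CH$ be the category of these bimodules, with $G$-equivariant bimodule maps as morphisms. As in Proposition \ref{prop:hom},
\begin{equation}\label{eq:homH}
\Hom(B_V,B_{V'})/p=\Hom_{G_\kk}(V_\kk,V'_\kk\otimes U_\kk).
\end{equation}

We write $*$ for $\otimes_U$. If $M$ is a Frobenius bimodule, then so are $B_V*M$ and $M*B_V$. Here $(g,h)$ acts on $B_V$ through $g$ in the first case and through $h$ in the second. Comparing reductions, we get
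\begin{equation}\label{eq:actions}
B_V*\tilde Q\cong(V_\kk\otimes Q)^\sim,\qquad\tilde Q*B_V\cong(Q\otimes F^*V_\kk)^\sim.
\end{equation}
This proves Theorem \ref{thm:main}(i).

\subsection{The two realizations}
The next two propositions prove Theorem \ref{thm:main}(ii).

\begin{prop}\label{prop:alg}
For a $G$-lattice $Y$, the module $\tilde Q\otimes_UY$ is naturally a $G$-lattice with reduction $Q\otimes F^*Y_\kk$.
\end{prop}
\begin{proof}
Let $(g,h)\in J(R)$ act by $(g,h)\otimes h$. By (b), the subgroup $1\times G^1(R)$ acts trivially. We obtain a representation of $G$ with the stated reduction, whose matrix coefficients lie in the completion $\O[G]^\wedge$. Since $G$ is simply connected, its differential also integrates to a rational representation of $G_K$. The two families of matrix coefficients have the same Taylor series at the identity. The Taylor expansion is injective on $\O[G]^\wedge$, because it is injective modulo $p$. So the coefficients lie in $K[G]\cap\O[G]^\wedge=\O[G]$.
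\end{proof}

\begin{prop}\label{prop:tr}
The module $\tr(\tilde Q)=\tilde Q/[U,\tilde Q]$ is naturally a finitely generated projective $\O\Gamma$-module. The map $v\otimes u\mapsto uv$ identifies its reduction with $Q|_\Gamma$.
\end{prop}
\begin{proof}
Make $\tilde Q$ into a $U$-module by letting $x\in\g$ act by $m\mapsto xm-mx$. Modulo $p$ this action is $v\otimes u\mapsto xv\otimes u-v\otimes ux$. By the PBW theorem, $\tilde Q/p$ is then free on $Q\otimes1$. So $\tilde Q$ is free on any free $\O$-submodule $\Lambda$ lifting $Q\otimes1$. As $U=\O\oplus\g U$, we get $\tilde Q=\Lambda\oplus[\g,\tilde Q]$. In particular $[\g,\tilde Q]$ is closed, and so it equals $[U,\tilde Q]$. Thus $\tr(\tilde Q)$ is free over $\O$ with reduction $Q$.

If $g\in G(\O)$ lifts an element of $\Gamma$, then $(g,g)\in J(\O)$ acts on $\tr(\tilde Q)$ by (a). By (b), it acts trivially when $g\in G^1(\O)$. So $\Gamma$ acts, and the reduction is $Q|_\Gamma$. A lattice with projective reduction is projective.
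\end{proof}

We write $\BS$ for the Frobenius bimodule attached to $\St$.

\begin{lemma}\label{lem:centre}
On $\BS$ we have $z_l=(z\circ F)_r$ for all $z\in Z$.
\end{lemma}
\begin{proof}
Since $\End_{G_r}(\St)=\kk$, Proposition \ref{prop:hom} gives $\End(\BS)/p=Z_\kk$. Hence $\End(\BS)=\hat Z$, acting on the right, and $z_l=z'_r$ for some $z'\in\hat Z$. Let $Y$ be the Weyl lattice of highest weight $\lambda-\rho$. By Proposition \ref{prop:alg}, the lattice $\BS\otimes_UY$ has character $\chi(F\lambda)$. So $z'(\lambda)=z(F\lambda)$ for all regular dominant $\lambda\in X$. A convergent power series on $\ft^*$ is determined by its values at these points.
\end{proof}

\section{Proof of the main theorem}

\subsection{The trace category}

\begin{defn}\label{def:trace}
The category $\Tr(\CH,\CC)$ has the same objects as $\CC$. Its module of morphisms $\Tr(M,M')$ is the $p$-adic completion of the quotient of
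\[
\bigoplus_{B\in\CH}\Hom(B*M,\,M'*B)
\]
by the relations $(1*\beta)\circ f=f\circ(\beta*1)$, for all $f\colon B*M\to M'*B'$ in $\CC$ and $\beta\colon B'\to B$ in $\CH$. The composite of $f\colon B*M\to M'*B$ and $f'\colon B'*M'\to M''*B'$ is $(f'*1)\circ(1*f)$.
\end{defn}

Let $f\colon B*M\to M'*B$, and let $(b_i)$ be a basis of $B$ as a left module. Write $f(b_i\otimes m)=\sum_jf_{ij}(m)\otimes b_j$, and put
\[
f_*(m)=\sum_if_{ii}(m)\in\tr(M').
\]
This is the Hattori--Stallings trace of the left $U$-linear map $b\mapsto f(b\otimes m)$. Hence it is independent of the basis and respects the relations of Definition \ref{def:trace}. If $b_iu=\sum_ju_{ij}b_j$, then
\[
f_*(um)=\sum u_{ij}f_{ji}(m),\qquad f_*(mu)=\sum f_{ji}(m)u_{ij}.
\]
So $f_*$ factors through $\tr(M)$. Computing in the basis $(gb_i)$ shows that it is $\Gamma$-equivariant. Computing in a product basis of $B'*B$ shows that $f\mapsto f_*$ respects composition. Thus $\tr$ extends to a functor from $\Tr(\CH,\CC)$ to projective $\O\Gamma$-modules.

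\subsection{A consequence of Lang's theorem}
In this subsection all groups and modules are over $\kk$. For $Q,Q'\in\CT$, let $\Tr_0(Q,Q')$ be the quotient of
\[
\bigoplus_{V\text{ tilting}}\Hom_G(V\otimes Q,\,Q'\otimes F^*V)
\]
by the relations $(1\otimes\beta)f=f(\beta\otimes1)$, for $G$-maps $f\colon V\otimes Q\to Q'\otimes F^*V'$ and $\beta\colon V'\to V$. The following is an additive form of the description of the trace of Frobenius in \cite{ADR}. We give a direct proof.

\begin{lemma}\label{lem:lang}
The partial trace over $V$ is an isomorphism from $\Tr_0(Q,Q')$ to $\Hom_\Gamma(Q,Q')$.
\end{lemma}
\begin{proof}
For a $G\times G$-module $I$, let $\Psi(I)$ be the coend, over tilting modules $V$, of the spaces $(I\otimes(V^*\boxtimes V))^{G\times G}$. Contraction gives a map $\Psi(I)\to I^{\Delta G}$ to the invariants of the diagonal. We claim that it is bijective when $I$ has a good filtration.

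If $I=V_1\boxtimes V_2^*$ with $V_1,V_2$ tilting, the map is composition,
\[
\int^V\Hom_G(V,V_1)\otimes\Hom_G(V_2,V)\to\Hom_G(V_2,V_1).
\]
This is bijective by the Yoneda lemma, so the claim holds for all tilting $I$. Both functors are right exact on short exact sequences of modules with good filtrations, and both commute with filtered colimits. A finite-dimensional module with a good filtration has a presentation by tilting modules in which the kernels have good filtrations. The claim follows.

Now let $I$ be induced from $Q^*\otimes Q'$ along $g\mapsto(g,Fg)$. This induction is exact, since the quotient is affine. So
\begin{equation}\label{eq:shapiro}
H^i\big(G\times G,\,I\otimes(Y_1\boxtimes Y_2)\big)=H^i\big(G,\,Q^*\otimes Q'\otimes Y_1\otimes F^*Y_2\big).
\end{equation}
Take $Y_1=\nabla(\kappa_1)$ and $Y_2=\nabla(\kappa_2)$. Then this space is finite-dimensional for $i=0$, and it vanishes for $i>0$ by Lemma \ref{lem:T}. By Donkin's criterion \cite[II.4.16]{RAG}, the module $I$ has a good filtration. By \eqref{eq:shapiro} we have $\Psi(I)=\Tr_0(Q,Q')$.

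Finally, $I^{\Delta G}$ consists of the regular maps $f\colon G\to Q^*\otimes Q'$ which satisfy $f(g^{-1}yF(g))=g^{-1}f(y)$. The Lang map is a $\Gamma$-torsor, so evaluation at $1$ identifies this space with $\Hom_\Gamma(Q,Q')$. Under these identifications, contraction is the partial trace.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
By Lemma \ref{lem:T}(d), every finitely generated projective $\O\Gamma$-module is a summand of some $\tr(\tilde Q)$. It remains to show that
\begin{equation}\label{eq:ff}
\Tr(\tilde Q,\tilde Q')\to\Hom_{\O\Gamma}(\tr\tilde Q,\tr\tilde Q')
\end{equation}
is bijective. The source is complete. The target is free of finite rank over $\O$, with reduction $\Hom_\Gamma(Q,Q')$. So it suffices to prove bijectivity modulo $p$. For the rest of the proof we write $V$ for $V_\kk$.

By Proposition \ref{prop:hom} and \eqref{eq:homH}, the reduction of the source is spanned by the $G_\kk$-maps
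\[
f\colon V\otimes Q\to Q'\otimes F^*(V\otimes U_\kk),
\]
and the relations are indexed by the $G_\kk$-maps $\beta\colon V'\to V\otimes U_\kk$. Call $f$ \emph{constant} if it lands in $Q'\otimes F^*V\otimes1$. Constant maps give a map
\[
\iota\colon\Tr_0(Q,Q')\to\Tr(\tilde Q,\tilde Q')/p.
\]
Its composite with \eqref{eq:ff} is the isomorphism of Lemma \ref{lem:lang}. So we only need to show that $\iota$ is surjective.

A given $f$ lands in $Q'\otimes F^*(V\otimes U_{\kk,\le n})$ for some $n$. Choose a surjection $\beta\colon V'\to V\otimes U_{\kk,\le n}$ such that $V'$ is tilting and the kernel $Y$ has a good filtration. By Lemma \ref{lem:T}(b), we have $\mathrm{Ext}^1_{G_\kk}(V\otimes Q,Q'\otimes F^*Y)=0$. Hence $f=(1*\beta)\circ f_0$ for a constant map $f_0\colon V\otimes Q\to Q'\otimes F^*V'$. In the trace category, $f$ therefore equals $f_0\circ(\beta*1)$.

The left action of $U_\kk$ on $Q\otimes F^*U_\kk$ is through $Q$. So $\beta*1$ is given by the composite $V'\otimes Q\to V\otimes U_\kk\otimes Q\to V\otimes Q$. Thus $f_0\circ(\beta*1)$ is constant, and $\iota$ is surjective.
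\end{proof}

\section{Infinitesimal characters}

\subsection{Eigenvalues of the centre}
The left and right actions of $Z$ on $M\in\CC$ induce the same action on $\tr(M)$, and it commutes with $\Gamma$. For $\lambda\in\ft^*\otimes\overline K$, let $\tr(M)_\lambda\subset\tr(M)\otimes\overline K$ be the generalized eigenspace. It depends only on $W\lambda$.

We use Kostant's theorem \cite{Ko75}, \cite[2.5]{BG}: if the character $(\lambda,\lambda')$ of $Z\otimes Z$ kills the annihilator of $B_V$, then $\lambda'+\mu\in W\lambda$ for some weight $\mu$ of $V$.

\begin{prop}\label{prop:link}
If $\tr(M)_\lambda\ne0$, then $\lambda=\lambda_{w,\mu}$ for some $w\in W$ and $\mu\in X$. If $\tr(M)_\lambda$ and $\tr(M')_{\lambda'}$ have an irreducible constituent in common, then $\lambda'\in W\lambda+X$.
\end{prop}
\begin{proof}
The bimodule $M$ is a summand of some $B_V*\BS$. By Lemma \ref{lem:centre} and Kostant's theorem, $w\lambda=F\lambda+\mu$ for some $w\in W$ and some weight $\mu$ of $V$. This is the first assertion.

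For $f\colon B*M\to M'*B$ and $z\in Z$ we have
\[
(f\circ(z_l*1))_*=z\circ f_*,\qquad(f\circ(z_r*1))_*=f_*\circ z.
\]
So for fixed $B$ the maps $f_*$ form a $Z\otimes Z$-submodule of $\Hom_\Gamma(\tr M,\tr M')$ which is killed by the annihilator of $B$. By Theorem \ref{thm:main}(iii), these submodules span. Kostant's theorem now gives the second assertion.
\end{proof}

This proves the first two statements of Theorem \ref{thm:DL}.

\subsection{Projective functors}
Let $\lambda,\lambda'\in X_\BQ$, and consider $\g_{\overline K}$-modules with generalized infinitesimal character $\lambda'$. A \emph{projective functor from $\lambda'$ to $\lambda$} is a direct summand of a functor $\pr_\lambda(V\otimes-)$ on these modules, where $\pr_\lambda$ is the projection to generalized infinitesimal character $\lambda$. We may take $V$ to be a tilting lattice. The morphisms from $V\otimes-$ to $V'\otimes-$ form the completion of $(V^*\otimes V'\otimes U(\g_{\overline K}))^G$ at $\lambda'$.

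A projective functor $\theta$ acts on classes of Verma modules by an operator $[\theta]\colon\BQ[W\lambda']\to\BQ[W\lambda]$. Let $1_{\lambda_1,\lambda_2}$ be the matrix unit sending $\lambda_2$ to $\lambda_1$. Let $D(\lambda,\lambda')$ be the span of the operators
\[
e(\lambda_1,\lambda_2)=\sum_{v\in W}1_{v\lambda_1,v\lambda_2},\qquad\lambda_1\in W\lambda,\quad\lambda_2\in W\lambda',\quad\lambda_1-\lambda_2\in X.
\]
By Bernstein--Gelfand \cite[3.3, 3.4]{BG}, the map $\theta\mapsto[\theta]$ identifies the rational split Grothendieck group of projective functors with $D(\lambda,\lambda')$. We have
\begin{equation}\label{eq:V}
[\pr_\lambda(V\otimes-)]=\frac1{|W|}\sum_{\lambda_1\in W\lambda,\ \lambda_2\in W\lambda'}\dim V_{\lambda_1-\lambda_2}\;e(\lambda_1,\lambda_2).
\end{equation}
If $W_\eta$ denotes the stabilizer of $\eta$, then
\begin{equation}\label{eq:product}
e(\lambda_1,\eta)\,e(\eta,\lambda_2)=\sum_{u\in W_\eta}e(\lambda_1,u\lambda_2).
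\end{equation}
The rule $F(e(\lambda_1,\lambda_2))=e(F\lambda_1,F\lambda_2)$ defines maps $D(\lambda,\lambda')\to D(F\lambda,F\lambda')$ which respect composition.

By Lemma \ref{lem:centre}, the right action of $Z$ on $B_V$ has generalized eigenvalue $F\lambda$ on $\tr(B_V*\BS)_\lambda$. So morphisms of projective functors from $F\lambda$ to $\lambda$ act on these spaces. We obtain an additive functor $\Theta_\lambda$ from such projective functors to $\overline K\Gamma$-modules, with
\[
\Theta_\lambda(\pr_\lambda(V\otimes-))=\tr(B_V*\BS)_\lambda.
\]
We also write $\Theta_\lambda$ for the induced linear map from $D(\lambda,F\lambda)$ to the rational span of the characters of $\Gamma$.

\begin{lemma}\label{lem:cyclic}
For $b\in D(\lambda,\lambda')$ and $a\in D(\lambda',F\lambda)$ we have
\[
\Theta_\lambda(ba)=\Theta_{\lambda'}(a\,F(b)).
\]
\end{lemma}
\begin{proof}
Suppose first that $b$ is the operator \eqref{eq:V} and $a=[\theta]$, where $\theta$ is a summand of $\pr_{\lambda'}(V'\otimes-)$. Choose tilting lattices $V^\pm$ with $\ch V^+-\ch V^-=\ch F^*V_\kk$. Tilting modules are determined by their characters, so \eqref{eq:actions} gives
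\[
(\BS*B_V)\oplus(B_{V^-}*\BS)\cong B_{V^+}*\BS.
\]
Exchanging the factors gives a $\Gamma$-isomorphism $\tr(B*M)\cong\tr(M*B)$, natural in $M$. Hence
\[
\tr(B_V*B_{V'}*\BS)\oplus\tr(B_{V'}*B_{V^-}*\BS)\cong\tr(B_{V'}*B_{V^+}*\BS),
\]
compatibly with the actions of $\Gamma$ and $\End(B_{V'})$. Take the generalized $F\lambda$-eigenspace for the right action of $Z$ on $B_{V'}$, and apply the idempotent which defines $\theta$. The first term becomes $\Theta_\lambda(ba)$. The other two become $\Theta_{\lambda'}(ab^\pm)$, where $b^\pm\in D(F\lambda,F\lambda')$ is the operator of $V^\pm$. Since $b^+-b^-=F(b)$, the lemma holds for this $b$ and all $a$.

The operators $b$ for which the lemma holds are closed under linear combinations and composition. They therefore include the operators attached by \eqref{eq:V} to $W$-orbit sums in $\BZ[X]$. Now let $b=e(\lambda_1,\lambda_2)$. Choose a regular $\eta\in\lambda_1+X$ such that, for $i=1,2$, the points of $W\lambda_i$ have distinct distances from $\eta$. This only excludes finitely many hyperplanes. The orbit sum of $\lambda_1-\eta$ then gives the operator $e(\lambda_1,\eta)$, and that of $\eta-\lambda_2$ gives $e(\eta,\lambda_2)$. Their product is $b$ by \eqref{eq:product}.
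\end{proof}

\begin{prop}\label{prop:Rprime}
For $w\in W$ and $\mu\in X$, the class function
\[
R'_w(\mu)=\Theta_\eta(e(w\eta,F\eta)),\qquad\eta\in\lambda_{w,\mu}+X\text{ regular},
\]
does not depend on $\eta$. For every $q$, formula \eqref{eq:DL} holds with $R'$ in place of $R$.
\end{prop}
\begin{proof}
Let $\lambda\in\eta+X$. By \eqref{eq:product} we have $e(w\lambda,F\lambda)=e(\lambda,\eta)\,e(w\eta,F\lambda)$. Lemma \ref{lem:cyclic} gives
\[
\Theta_\lambda(e(w\lambda,F\lambda))=\Theta_\eta\big(e(w\eta,F\lambda)\,e(F\lambda,F\eta)\big)=\sum_{u\in W_\lambda}\Theta_\eta\big(e(w\eta,Fu^{-1}\eta)\big).
\]
For regular $\lambda$ this proves the independence of $\eta$. For $\lambda=\lambda_{w,\mu}$, the right-hand side is $\sum_{u\in W_\lambda}R'_{wu}(\mu)$, because $\lambda_{wu,\mu}=\lambda$ and $u^{-1}\eta\in\lambda+X$. Substituting this in \eqref{eq:V} gives the formula for $Q=V_\kk\otimes\St$.

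For general $Q$, Lemma \ref{lem:T}(c) gives $Q\oplus(V^-\otimes\St)\cong V^+\otimes\St$ for suitable tilting modules $V^\pm$. The formula follows by additivity.
\end{proof}

\subsection{Comparison with Deligne--Lusztig characters}
The next proposition completes the proof of Theorem \ref{thm:DL}.

\begin{prop}\label{prop:compare}
If $q>4N|W|+1$, then $R'_w(\mu)=R_w(\mu)$.
\end{prop}
\begin{proof}
Fix an irreducible character $\pi$ of $\Gamma$, and put $d_w(\mu)=\langle R'_w(\mu)-R_w(\mu),\pi\rangle$. This is a function on $X/(w-F)X$, so it has a Fourier expansion
\[
d_w(\mu)=\sum_{t\in T_w}c_w(t)\,\mu(t).
\]
We bound the supports of $d_w$ and $c_w$.

The map $\mu\mapsto\lambda_{w,\mu}$ embeds $X/(w-F)X$ in $X_\BQ/X$. So by Proposition \ref{prop:link}, the character $\pi$ occurs in $R'_w(\mu)$ for at most $|W|$ classes $\mu$. The same holds for $R_w(\mu)$ by the disjointness theorem \cite[6.3]{DL}. Thus $|\mathrm{supp}\,d_w|\le2|W|$.

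Both $R'_w(\mu)$ and $R_w(\mu)$ are unchanged when $(w,\mu)$ is replaced by $(v'wv^{-1},v'\mu)$, where $v\in W$ and $v'=FvF^{-1}$. So $\sum_wd_w$ is a $W$-invariant function on $X$. Summing Proposition \ref{prop:Rprime} over $\lambda$ and comparing with \eqref{eq:proj}, we see that this function is orthogonal to all tilting characters. Hence $\sum_wd_w=0$. Distinct elements of $T(\kk)$ give linearly independent functions on $X$. So $c_w(t)=0$ unless $t$ also lies in $T_{w'}$ for some $w'\ne w$. Such a $t$ has a nontrivial stabilizer in $W$. As $G$ is simply connected, $t$ is then killed by a root.

Let $\alpha$ be a root and $n$ its order in $X/(w-F)X$, so that $n\alpha=(w-F)\nu$ with $0\ne\nu\in X$. Some $W$-conjugate of $\alpha^\vee$ is nonzero on $\nu$, so $\|\nu\|\ge\|\alpha\|/2$. Since $n\|\alpha\|\geq(q-1)\|\nu\|$, we get $n\ge(q-1)/2$. The kernel of $\alpha$ has index $n$ in $T_w$, and therefore $|\mathrm{supp}\,c_w|\le2N|T_w|/(q-1)$.

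It follows that $|\mathrm{supp}\,d_w|\cdot|\mathrm{supp}\,c_w|<|T_w|$. For a nonzero function on a finite abelian group, this product is at least the order of the group \cite[Ch.~14]{Te}. Hence $d_w=0$.
\end{proof}

\begin{corollary}
Assume $q>4N|W|+1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item An irreducible constituent of $\tr(M)_\lambda$ is unipotent if and only if $\lambda\in X$.
\item Let $\lambda\in X$ be regular dominant and $x\in W$. Let $\theta_x$ be the projective functor which takes the Verma module of $F\lambda$ to the projective cover of the Verma module of $x\lambda$. Then $\Theta_\lambda(\theta_x)$ has character $\sum_{y\le x}P_{y,x}(1)R_y(0)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The character $\mu$ of $T_w$ is trivial exactly when $\lambda_{w,\mu}\in X$. So (a) follows from \eqref{eq:DL} and \cite[6.3]{DL}. For (b), the Kazhdan--Lusztig multiplicity formula and BGG reciprocity give $[\theta_x]=\sum_yP_{y,x}(1)\,e(y\lambda,F\lambda)$.
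\end{proof}

\section{Comparison with the algebraic group}

In this section we prove Theorem \ref{thm:generic}. Genericity of $\lambda$ depends only on $W\lambda+pX$. If a $c$-generic weight exists, then $p$ is at least a constant multiple of $c$. So by enlarging $c$ we may assume that $p$ is large. We may also assume that, for $\nu$ in any given finite subset of $X$,
\begin{equation}\label{eq:gen}
\eta\in W\lambda+pX\ \text{ and }\ \eta+\nu\in W\lambda+pX\quad\Longrightarrow\quad\nu=0.
\end{equation}

\begin{lemma}\label{lem:PRV}
For every $b'$ there is a constant $c$ with the following property. Suppose that a $c$-generic weight exists, and let $A$ be a finite-dimensional $G_\kk$-module with weights of norm at most $b'$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The module $A$ is a direct sum of simple Weyl modules, and $(A\otimes U_\kk)^G$ is free over $Z_\kk$ of rank $\dim A^T$.
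\item Let $L$ be a simple $G_\kk$-module of highest weight $\kappa-\rho$, with $\kappa$ being $c$-generic. Then the image of $(A\otimes U_\kk)^G$ in $A\otimes\End_\kk(L)$ has dimension at least $\dim A^T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $p$, the first assertion follows from the linkage principle. So we may assume that $A=V_\kk$ for one of finitely many Weyl modules $V$ over $\BZ$. Put $m=\dim A^T$.

By Kostant \cite{Ko63}, the module $(V\otimes U(\g_\BQ))^G$ has a basis $u_1,\dots,u_m$ over the centre which is compatible with the PBW filtration. The Harish-Chandra projections of the $u_i$ lie in $V^T\otimes\BQ[\ft^*]$ and form a square matrix. By Parthasarathy--Ranga Rao--Varadarajan \cite[Theorem 4.2]{PRV}, its determinant is a nonzero constant times a product of factors $\alpha^\vee-j$ with $j\in\BZ$.

For large $c$, the $u_i$ are $p$-integral, and this determinant is nonzero modulo $p$ at every $c$-generic $\kappa$. The projection, evaluated at $\kappa$, is the matrix coefficient at the highest weight vector of $L$. This proves (b). It also shows that the $u_i$ are linearly independent over $Z_\kk$. By the good filtration property, the spaces $(A\otimes U_{\kk,\le n})^G$ and $U_{\kk,\le n}^G$ have the same dimensions as in characteristic zero. Hence the $u_i$ span.
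\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Define a $G_\kk$-module $A$ by $F^*A=\End_{G_r}(Q)$. Its weights have norm at most $2b$, so Lemma \ref{lem:PRV} applies to $A$ and its subquotients. Put $m=\dim A^T$. By Proposition \ref{prop:hom} we have $\sE/p=(A\otimes U_\kk)^G$. So $\sE$ is free of rank $m$ over $\hat Z$, acting on the right.

\emph{Step 1: the family.} Let $(Q_i)$ be the radical series of $Q$ over $G_r$, and define $A_i\subset A$ by $F^*A_i=\Hom_{G_r}(Q,Q_i)$. Since $A$ is semisimple, the submodules $(A_i\otimes U_\kk)^G$ filter $\sE/p$ with quotients $(A_i/A_{i+1}\otimes U_\kk)^G$. These quotients are free for the right action of $Z_\kk$, and $z_l$ acts on them by the scalar $z(\lambda)$.

Choose polynomial generators $z^1,\dots,z^n$ of $Z$ which vanish at $\lambda$. The elements $z^j_r-tz^j_l$ are central in $\sE\langle t\rangle$. By the above, they form a regular sequence on $(\sE/p)[t]$, with quotient free of rank $m$ over $\kk[t]$. Hence
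\[
\sE\langle t\rangle/(z^1_r-tz^1_l,\dots,z^n_r-tz^n_l)
\]
is complete and $p$-torsion-free, and is free of rank $m$ over $\O\langle t\rangle$. Its fibres at $t=0$ and $t=1$ are the two quotients of $\sE$ in the theorem.

These quotients map to the two endomorphism rings by functoriality. It now suffices to show that each of the maps
\[
\sE/p\to\End_{G_\kk}(Q\otimes F^*Y_\kk),\qquad\sE/p\to\End_\Gamma(Q)
\]
has image of dimension at least $m$ and target of dimension at most $m$.

\emph{Step 2: the algebraic group.} The module $Y_\kk$ is simple and tilting, and the first map is $(A\otimes U_\kk)^G\to(A\otimes\End_\kk Y_\kk)^G$. Lemma \ref{lem:PRV}(b) bounds its image. The dimension of its target is the coefficient of $\chi(\lambda)$ in $\sum_\nu\dim A_\nu\,\chi(\lambda+\nu)$. This is $m$ by \eqref{eq:gen}.

\emph{Step 3: the image of the second map.} The element $\sum a\otimes u$ acts on $Q$ by $v\mapsto\sum u\,a(v)$. Thus $(A_i\otimes U_\kk)^G$ maps $Q$ into $Q_i$. Since $Q$ is projective over $G_r$, we have $A_i/A_{i+1}=\bigoplus_LA_{i,L}$, where
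\[
F^*A_{i,L}=\Hom_{G_r}(Q,L)\otimes\Hom_{G_r}(L,Q_i/Q_{i+1}).
\]
Here $L$ runs over the simple $G_\kk$-modules with $q$-restricted highest weight and infinitesimal character $\lambda$. The map induced on the $i$-th quotient of our filtration is
\[
\bigoplus_L(A_{i,L}\otimes U_\kk)^G\to\bigoplus_LA_{i,L}\otimes\End_\kk(L)\hookrightarrow\Hom_\kk(Q,Q_i/Q_{i+1}).
\]
By Lemma \ref{lem:PRV}(b), its image has dimension at least $\dim(A_i/A_{i+1})^T$. Summing over $i$ gives the lower bound $m$.

\emph{Step 4: the target of the second map.} We argue as in \cite{BNP}. With $I$ as in the proof of Lemma \ref{lem:lang}, we have $\End_\Gamma(Q)=(I\otimes\kk[G])^{G\times G}$. The module $\kk[G]$ is filtered by the modules $\Delta(\kappa)^*\boxtimes\nabla(\kappa)$, each occurring once \cite[II.4.20]{RAG}. By \eqref{eq:shapiro},
\[
\dim\End_\Gamma(Q)\le\sum_\kappa\dim\Hom_{G_\kk}\big(\Delta(\kappa)\otimes Q,\,Q\otimes F^*\nabla(\kappa)\big).
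\]
In each term the source has a Weyl filtration and the target has a good filtration. So the term is the scalar product of their characters, which are
\[
\sum_\nu\dim Q_\nu\,\chi(\kappa+\rho+\nu)\qquad\text{and}\qquad\sum_\mu m_\mu\,\chi(F(\kappa+\rho)+\mu).
\]
Here $\|\nu\|\le bq$. Also $\|\mu\|\le(b+\|\rho\|)q$, because $\mu+(q-1)\rho$ is a weight of $Q$. So the term vanishes unless $(q-1)\|\kappa+\rho\|\le(2b+\|\rho\|)q$. This confines $\kappa$ to a finite set depending only on $b$, and we may assume \eqref{eq:gen} for the weights of these $\Delta(\kappa)$.

The characters of $Q$ and of $Q\otimes F^*\nabla(\kappa)$ involve only the $\chi(\eta)$ with $\eta\in W\lambda+pX$. By \eqref{eq:gen}, the corresponding part of $\ch\Delta(\kappa)\cdot\ch Q$ is $\dim\Delta(\kappa)^T\cdot\ch Q$. So the term of $\kappa$ equals
\[
\dim\Delta(\kappa)^T\cdot\dim\Hom_{G_\kk}(Q,Q\otimes F^*\nabla(\kappa))=\dim\Delta(\kappa)^T\cdot\dim(A\otimes\nabla(\kappa))^G.
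\]
As $A$ is a sum of simple Weyl modules, these numbers add up to at most $m$.
\end{proof}

\begin{remark}
For large $p$, the projective cover of a simple $G_r$-module extends to a module in $\CT$ with weights of norm at most $2q\|\rho\|$ \cite[II.11.11, II.E.9]{RAG}. So the projective cover of every simple $\kk\Gamma$-module with sufficiently generic highest weight is a summand of a module $\tr(\tilde Q)$ to which Theorem \ref{thm:generic} applies.
\end{remark}

\section{Computation of an endomorphism ring}

\begin{proof}[Proof of Theorem \ref{thm:endo}]
Let $X_0$ be the root lattice. Since $p$ is very good, $pX\cap X_0=pX_0$. Since $\mu$ lies in the lowest alcove, its stabilizer in $W\ltimes pX_0$ is trivial, and the shortest elements of its orbit are those of $W\mu$. This has two consequences. First, $\mu\bmod p$ has trivial stabilizer in $W$. Second, let $V$ be the indecomposable tilting module of highest weight $\mu$. Then the weights of $V$ in $W\mu+pX$ are exactly those in $W\mu$.

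Let $Q$ be the summand of $V\otimes\St$ with generalized infinitesimal character $\mu$. By the above, $\ch Q=\ch\St\cdot\sum_we^{w\mu}$. Put $P=\tr(\tilde Q)$. By Theorem \ref{thm:DL}, its character is $\sum_wR_w(\mu)$, and $Z$ acts on the constituent $R_w(\mu)$ by evaluation at
\[
w\lambda_{w,\mu}=\mu+x_w,\qquad\text{where }x_w=F\lambda_{w,\mu}.
\]
The constituents are distinct and have values in $K$, so $\End(P)$ is an order in $\prod_{w\in W}\O$.

The map $\ft^*\to\ft^*/W$ is \'etale at $\mu\bmod p$. So the completion of $Z$ at that point is $\O[[x]]$, where $\mu+x$ is the variable point of $\ft^*$. This ring maps to $\End(P)$ by evaluation at the points $x_w$. These points are distinct, because $\lambda_{w,\mu}\equiv w^{-1}\mu\bmod p$.

Let $f_1,\dots,f_n$ be homogeneous generators of $\O[\ft^*]^W$, and put
\[
g_i(x)=f_i(x)-f_i(F(x+\mu)),\qquad C=\O[[x]]/(g_1,\dots,g_n).
\]
Since $g_i\equiv f_i\bmod p$, the ring $C/p$ is the coinvariant algebra. So $C$ is a complete intersection, free of rank $|W|$ over $\O$. For each $w$ we can write $g_i(x)=f_i(x)-f_i(Fw^{-1}(x+\mu))$, and we have $Fw^{-1}(x_w+\mu)=x_w$. Hence the $g_i$ vanish at the $|W|$ points $x_w$, and
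\[
C\subset\End(P)\subset\prod_{w\in W}\O.
\]

It remains to compare colengths. The same expression for $g_i$ gives the Jacobian
\[
j_w=\det dg(x_w)=\det df(x_w)\cdot\det(1-Fw^{-1}).
\]
The second factor is a unit. The polynomial $\det df$ is a constant times $\prod_{\alpha>0}\alpha^\vee$, and it takes a unit value at $\lambda_{w,\mu}$ by \'etaleness. Hence $j_w\in q^N\O^\times$. By Tate's theorem on finite flat complete intersections \cite[Appendix]{MR}, the lattice $C$ is self-dual for the form $\sum_wj_w^{-1}a_wb_w$.

On the other hand, $\End(P)$ is self-dual for the standard symmetrizing form
\[
|\Gamma|^{-1}\,\mathrm{Trace}(ab,P)=\sum_w\frac{a_wb_w}{q^N|T_w|}.
\]
Both forms are diagonal, with coefficients in $q^{-N}\O^\times$. So both lattices have colength $\frac12|W|\,v_p(q^N)$ in $\prod_w\O$, and $C=\End(P)$. This ring is local, so $P$ is indecomposable.
\end{proof}

For $SL_2(q)$, the ring is $\O[[x]]/(x^2-q^2(x+\mu)^2)$. It consists of the pairs of elements of $\O$ which are congruent modulo $q$, and its two points correspond to characters of degrees $q+1$ and $q-1$. For $q=p$ this recovers the familiar ring attached to a nonexceptional edge of the Brauer tree.

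\end{document}
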